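\documentclass[11pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.3in, right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\K{\mathbb{K}}
\def\L{\mathbb{L}}
\def\H{\mathbb{H}}
\def\pone{\mathbb{P}^1}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\ord{\operatorname{ord}}
\def\Res{\operatorname{Res}}
\def\Rat{\operatorname{Rat}}
\def\Poly{\operatorname{Poly}}
\newcommand{\val}[1]{\left| #1 \right|_{\mathrm{o}}}
\newcommand{\nor}[1]{\left\| #1 \right\|}

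\begin{document}

\title[Transversality at Infinity]{Transversality at Infinity: Critical Orbit Relation Curves and Density of Hyperbolicity over Puiseux Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the Euler characteristic of every curve of rational maps, of any degree, defined by critical orbit relations. By the same method we prove that hyperbolic rational maps, and hyperbolic polynomials, are dense over the completed field of Puiseux series in every degree.
\end{abstract}

\maketitle

\section{Introduction}

A family of rational maps is most accessible when only one critical orbit is free. Relations imposed on the other critical orbits cut out an algebraic curve in moduli space, called a \emph{critical orbit relation curve} (COR curve). The best known examples are the dynatomic curves of the quadratic polynomials, and the curves of cubic polynomials or quadratic rational maps with a periodic critical point. Their Euler characteristics were found by Bousch~\cite{Bousch}, by Bonifant, Kiwi and Milnor~\cite{BKM}, and by Kiwi~\cite{Kiwi25}, respectively. Kiwi identified the mechanism behind the last two computations: at each puncture, a parameter derivative and a dynamical derivative have the same order, up to an explicit correction. He asked how far such \emph{asymptotics of transversality} extend to general COR curves. We show that they extend to all of them. The method also settles the density of hyperbolicity over the field of Puiseux series.

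To state the first result, let $f$ be a rational map of degree $d\ge2$, and let $B=A\cup\{v\}\subset\pone_\C$ be finite, with $v\notin A$ and $|A|\ge3$. Assume that $f$ sends $A$ and all its critical points into $B$, and that $v$ lies in the forward orbit of a critical value. Label the critical points and the points of $B$. Record their local degrees at the critical points, the images of the critical points and of the points of $A$, and which critical points lie in $A$. The conjugacy classes of labelled maps with a given record form a smooth affine curve (\S\ref{ss:transversality}). By a COR curve we mean any union $X$ of its components.

For example, if all critical points but one are preperiodic, $A$ may be the union of their orbits and $v$ the free critical value. Collisions between two infinite critical orbits are covered by placing initial segments of these orbits in $A$. Normalize three points of $A$ to be $0,1,\infty$, so that the other labelled points are meromorphic functions on the smooth compactification $\widehat X$.

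\begin{introtheorem}\label{A}
For every COR curve $X$,
$$\chi(X)=-\sum_{x\in\widehat X\setminus X}\ \max_{a\in A\setminus\{\infty\}}\ord_x(v-a).$$
\end{introtheorem}

The punctures of $X$ include the postcritically finite parameters where $v$ falls into $A$. The sum is the degree of the cotangent line class $\psi_v$ of $\overline{M}_{0,B}$ on $\widehat X$. The formula holds component by component and contains the three results quoted above (\S\ref{ss:examples}). It does not count the punctures.

For polynomials with periodic critical points the sum can be evaluated in every degree. Fix $d\ge3$ and periods $p_1,\dots,p_{d-2}$ with sum $n\ge2$. Let $\cS$ be the curve of monic centered polynomials of degree $d$, with labelled critical points $c_1,\dots,c_{d-2},c$, such that the $c_i$ lie in distinct cycles of exact periods $p_i$.

\begin{introtheorem}\label{B}
The curve $\cS$ is smooth. If $\cS'$ is a union of components of $\cS$ and $\Delta$ is the number of points of $\cS'$ where $c=c_1$, then
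$$\chi(\cS')=(2-n)\Delta .$$
If the $p_i$ are distinct and $\cS'=\cS$, then $\Delta=\frac1d\prod_i\sum_{k|p_i}\mu(p_i/k)\,d^k$.
\end{introtheorem}

A component has between $1$ and $\Delta$ punctures, so its genus is $(n/2+O(1))\Delta$. The case $d=3$ is the formula of~\cite{BKM}. For qualitative results on the growth of genus and gonality of dynatomic curves in general families, see Ji and Xie~\cite{JiXie}.

Degenerating families of complex maps are single maps over $\L$, the completion of the field of Puiseux series. Following Benedetto~\cite{BenHyp}, call $\varphi\in\L(z)$ \emph{hyperbolic} if none of its critical points in $\pone_\L$ belongs to the Julia set.

\begin{introtheorem}\label{C}
For every $d\ge2$, the hyperbolic maps contain an open and dense subset of $\Rat_d(\L)$. The same holds in the space $\Poly_d(\L)$ of polynomials.
\end{introtheorem}

This is the counterpart over $\L$ of Fatou's conjecture; it does not bear on the complex conjecture itself. The closest earlier results are Kiwi's descriptions of cubic polynomials and quadratic rational maps over $\L$~\cite{Kiwi06,Kiwi14}, and the work of Kiwi and Nie on tame polynomials~\cite{KiwiNie}. Theorem~\ref{C} involves no restriction on the degree or on the recurrence of critical points.

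The proofs in~\cite{BKM,Kiwi25} rest on a detailed description of the degenerations in the family at hand. We need no such description. Following Thurston and Epstein~\cite{DH,EpsteinFS,EpsteinT}, we express transversality as the injectivity of $\nabla=1-f_*$ on quadratic differentials. These carry a natural non-Archimedean norm (cf.~\cite{Temkin}). Our Main Lemma says that $\nabla$ is an \emph{isometry} for this norm at every puncture of a COR curve. With several free critical orbits, we show that $\nabla$ differs from an isometry by a bounded determinant, however long the orbit segments are; this gives Theorem~\ref{C}. Both facts come from applying Thurston's contraction principle to the nearby complex maps, at all scales at once. Degenerations of COR curves were studied through stable curves by Ramadas and Silversmith~\cite{RS}. The idea of charging rescaling limits to critical orbits, used in \S\ref{ss:exceptional}, is due to Kiwi~\cite{Kiwi15}.

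The sections are arranged as follows.

In \S\ref{s:prelim} we collect background and define the norm.

In \S\ref{s:asymptotics} we state the Main Lemma and deduce Theorems~\ref{A} and~\ref{B} from it.

In \S\ref{s:almost} we describe almost invariant differentials, and in \S\ref{s:main} we prove the Main Lemma.

In \S\ref{s:density} we prove Theorem~\ref{C}.

\section{Preliminaries}\label{s:prelim}

\subsection{Transversality}\label{ss:transversality}
For a finite set $A\subset\pone$ with $|A|\ge3$, let $Q(A)$ be the space of rational quadratic differentials whose poles are simple and lie in $A$. It has dimension $|A|-3$ and is the cotangent space to $M_{0,A}$. If $\infty\in A$ is kept fixed, the pairing of $q=h(z)\,dz^2$ with a velocity $\tau=(\dot a)$ is $\langle q,\tau\rangle=\sum\dot a\,\Res_aq$, where $\Res_aq$ is the residue of $h$.

The push-forward $f_*q$ is the sum of the pull-backs of $q$ by the inverse branches of $f$. A simple pole at a non-critical point $a$ contributes $\Res_aq/f'(a)$ to the residue at $f(a)$. If $B$ contains $A$, $f(A)$ and the critical values, we obtain
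$$\nabla:=1-f_*:Q(A)\to Q(B).$$

\begin{theorem}[Thurston, Epstein~\cite{DH,EpsteinFS,EpsteinT}]\label{t:epstein}
The map $\nabla$ is injective unless $f$ is a flexible Latt\`es map with postcritical set in $A$. Suppose it is injective. Consider the deformations of $(f,B)$ that preserve the local degrees and the relations $f(a)=b\in B$, for $a$ critical or in $A$. Modulo conjugacy, these conditions define a smooth reduced variety, whose cotangent space is identified by $\langle\cdot,\cdot\rangle$ with $Q(B)/\nabla Q(A)$.
\end{theorem}

The statement is algebraic, so it also holds over $\L$. On a COR curve $X$ the point $v\notin A$ is postcritical. Hence $\nabla$ is injective, and $X$ is smooth of dimension one. Moreover, $X$ is closed in a Hurwitz space, which is a finite cover of $M_{0,B}$. Therefore the configuration $B$ degenerates at every puncture of $X$.

\subsection{Puiseux series and the Berkovich line}\label{ss:berk}
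Let $\K\subset\L$ be the field of convergent Puiseux series in $t$. It is algebraically closed and dense in $\L$. Put $\val{z}=\exp(-\ord_0z)$, and let $\mathfrak O$ be the ring of integers of $\K$. Objects over $\K$ can be evaluated at small $t$ on a ray $t=re^{i\vartheta}$, with $t^\alpha=r^\alpha e^{i\alpha\vartheta}$. We write $\varphi_t$, $q_t$ for the resulting complex objects, and take $\vartheta=0$ unless stated otherwise.

For the following facts see~\cite{BenBook,Kiwi15}. The non-classical points of the Berkovich line over $\L$ form a metric tree $\H$. A \emph{direction} at a type II point $\xi$ is a component of the complement of $\xi$; it is an open disk. An affine coordinate over $\K$ in which $\xi$ is the Gauss point identifies the set $T_\xi$ of directions with $\pone_\C$.

Let $\varphi\in\K(z)$ have degree $d$. It induces non-constant complex rational maps $\varphi_\xi:T_\xi\to T_{\varphi(\xi)}$, whose degrees add up to $d$ over each fiber of $\varphi$. In coordinates at $\xi$ and $\varphi(\xi)$, the maps $\varphi_t$ converge to $\varphi_\xi$ away from finitely many points. A short segment leaving $\xi$ in the direction $D$ is stretched by the local degree $\deg_D\varphi_\xi$. All but finitely many directions are \emph{good}, meaning that $\varphi(D)=\varphi_\xi(D)$.

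Since the residue characteristic is zero, the preimage of an open disk containing at most one critical value is a disjoint union of open disks. These map bijectively if there is no critical value. In particular:
\begin{equation}\label{eq:good}
\text{if $\varphi_\xi(D)$ contains no critical value of $\varphi$, then $D$ is good and $\deg_D\varphi_\xi=1$.}
\end{equation}

The \emph{core} of a finite set $A\subset\pone_\K$ is the subtree spanned by the branch points of its convex hull. Each component of the complement of the core is an open disk containing at most one point of $A$. An \emph{edge} is a segment of the core joining consecutive branch points.

\subsection{A norm on quadratic differentials}\label{ss:norm}
Let $q=h(z)\,dz^2\neq0$ be defined over $\K$. For $\xi\in\H$ of radius $r$, put
$$\nor{q}_\xi:=r^2\,|h|_\xi .$$
This does not depend on the coordinate, and $\nor{\varphi^*q}_\xi=\nor{q}_{\varphi(\xi)}$. If $\xi$ has type II and $\nor q_\xi=e^{-\alpha}$, then $t^{-\alpha}q_t$ converges, in a coordinate at $\xi$, to a differential $q_\xi\ne0$ on $T_\xi$. Its order $n(D)$ at a direction $D$ is the number of zeros minus the number of poles of $q$ in $D$. Thus $\sum_Dn(D)=-4$. The function $\log\nor q_\xi$ is continuous and piecewise affine on segments, and
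\begin{equation}\label{eq:slope}
\text{its slope in the direction $D$ is }-(n(D)+2).
\end{equation}
For $q\in Q(A)$ it therefore decreases strictly as we move away from the core of $A$. We define $\nor q:=\max_\xi\nor q_\xi$.

Let $\eta$ be a type II point, and let $U\subset T_\eta$ be a small round disk avoiding a suitable finite set. For small $t$ the $d$ inverse branches $g_{j,t}$ of $\varphi_t$ are defined on $U$. Each converges, in a coordinate at some preimage $\xi_j$ of $\eta$, to an inverse branch $g_j$ of $\varphi_{\xi_j}$, and every such branch occurs once. Uniformly on $U$,
\begin{equation}\label{eq:branches}
g_{j,t}^*q_t=t^{\alpha_j}\bigl(g_j^*q_{\xi_j}+o(1)\bigr),\qquad\text{where }\nor q_{\xi_j}=e^{-\alpha_j}.
\end{equation}
Hence $\nor{\varphi_*q}_\eta\le\max_j\nor q_{\xi_j}$, and $\nor{\nabla q}\le\nor q$.

Put $\omega_{ab}=\frac{dz}{z-a}-\frac{dz}{z-b}$. For four distinct points, we call $\omega_{ab}\,\omega_{a'b'}$ an \emph{elementary} differential. As a cotangent vector it is $d\log\kappa$, where
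$$\kappa=\frac{(a-a')(b-b')}{(a-b')(b-a')}.$$
Its norm at $\xi$ is at most $1$, with equality exactly on $[a,b]\cap[a',b']$. Over $\C$, it is equivalent to $(\kappa-1)\,dz^2/(z(z-\kappa)(z-1))$, whence
\begin{equation}\label{eq:elementary}
\int|\omega_{ab}\,\omega_{a'b'}|=2\pi\bigl|\log|\kappa|\bigr|+O(1).
\end{equation}

\begin{lemma}\label{l:ball}
Let $\infty\in A\subset\pone_\K$.
\begin{enumerate}
\item The unit ball of $Q(A)$ has an $\mathfrak O$-basis of elementary differentials.
\item If $y\notin A$, the quotient norm on $Q(A\cup\{y\})/Q(A)$ is $\rho\val{\Res_yq}$, where $\rho=\min_{a\in A\setminus\{\infty\}}\val{y-a}$.
\item If $q\in Q(A)$ and $\nor q\le e^{-\delta}$, then $\int|q_t|=O\bigl(|t|^\delta\log(1/|t|)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=h\,dz^2\in Q(A\cup\{y\})$. The function $(z-y)h$ has no pole in the open disk of radius $\rho$ about $y$. The maximum principle gives $\rho\val{\Res_yq}\le\nor q$. Equality holds for $\omega_{yb}\,\omega_{a\infty}$, where $a\in A$ is nearest to $y$ and $b$ is another finite point of $A$. This proves (2). Adding the points of $A$ one at a time gives (1), and then (3) follows from \eqref{eq:elementary}.
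\end{proof}

In orthonormal bases, $\nabla:Q(A)\to Q(B)$ has a matrix over $\mathfrak O$, which can be put in Smith normal form. The absolute values of the diagonal entries are the \emph{singular values} of $\nabla$. We denote their product by $\val{\det\nabla}$. Suppose $\nabla$ is injective, $q_1,\dots,q_k$ is a basis of $Q(A)$, and $\theta$ lies in the top exterior power of the cokernel, endowed with the quotient norm. Then
\begin{equation}\label{eq:det}
\nor{\nabla q_1\wedge\dots\wedge\nabla q_k\wedge\theta}=\val{\det\nabla}\,\nor{q_1\wedge\dots\wedge q_k}\,\nor\theta .
\end{equation}

\section{Asymptotics of Transversality}\label{s:asymptotics}

\subsection{Statement of the Main Lemma}
Let $x$ be a puncture of a COR curve $X$, with local parameter $t$. The maps near $x$ define one map $\varphi\in\K(z)$, with marked sets $A\subset B\subset\pone_\K$.

\begin{lemma}[Main]\label{l:main}
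For all $q\in Q(A)$ we have $\nor{\nabla q}=\nor q$.
\end{lemma}

The proof is given in \S\ref{s:main}.

Extend the pairing with $\tau:=t\,\partial_t$ linearly over $\K$. On an elementary differential,
\begin{equation}\label{eq:tau}
\langle d\log\kappa,\tau\rangle=t\kappa'/\kappa,\qquad\text{whose value at $t=0$ is }\ord_0\kappa .
\end{equation}
Since $B$ degenerates, some $\ord_0\kappa$ is nonzero. By Lemma~\ref{l:ball}, the functional $\langle\cdot,\tau\rangle$ has norm exactly $1$ on $Q(B)$. By Theorem~\ref{t:epstein}, its kernel is $\nabla Q(A)$.

\subsection{A canonical one-form and the Euler characteristic}

\begin{proof}[Proof of Theorem~\ref{A}, assuming Lemma~\ref{l:main}]
At a point of $X$, choose a basis $q_1,\dots,q_k$ of $Q(A)$ and $q'\in Q(B)$ with $\Res_vq'=1$. There is a unique $\theta\in Q(B)/\nabla Q(A)=T^*X$ such that
$$\nabla q_1\wedge\dots\wedge\nabla q_k\wedge\theta=q_1\wedge\dots\wedge q_k\wedge q'.$$
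It is nonzero and independent of the choices. So $\theta$ is an algebraic one-form without zeros or poles on $X$.

At a puncture $x$, the Main Lemma gives $\val{\det\nabla}=1$. By \eqref{eq:det} and Lemma~\ref{l:ball}\,(2), the quotient norm of $\theta$ is $\min_a\val{v-a}$. This norm also equals $\val{\langle\theta,\tau\rangle}$. Therefore
$$\ord_x\theta+1=\max_{a\in A\setminus\{\infty\}}\ord_x(v-a).$$
Summing over the punctures and using $\deg\theta=-\chi(\widehat X)$ gives the theorem.
\end{proof}

A change of affine coordinate, with coefficients meromorphic on $\widehat X$, multiplies all the functions $v-a$ by a common factor. So the formula holds in any such coordinate if we sum over all $x\in\widehat X$. It also passes to finite unbranched covers of $X$.

\subsection{Polynomial curves and earlier formulas}\label{ss:examples}

\begin{proof}[Proof of Theorem~\ref{B}]
Superattracting cycles cannot merge or change period, so $\cS$ is closed in affine space. Let $A$ consist of $\infty$ and the $n$ points of the marked cycles, and let $v=f(c)$. The part $\cS^\circ$ of $\cS'$ where $v\notin A$ is an unbranched cover of a COR curve.

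Consider a parameter with $v=a\in A$. By Theorem~\ref{t:epstein} with $B=A$, no nonzero tangent vector preserves all the critical relations. If $c\notin A$, it follows that $\cS$ is smooth there, with local coordinate $v-a$. If $c=a'\in A$, the same holds with local coordinate $c-a'$. In that case $v-a=\int_{a'}^cf'$ vanishes to order $3$ if $a'$ is one of the $c_i$, and to order $2$ otherwise.

Now consider a puncture of $\cS$, and let $\xi$ be the boundary point of the smallest closed disk $D_0$ containing the filled Julia set of $\varphi$. This disk has radius $R>1$, and it maps with degree $d$ onto a disk of radius $R^d$ (see~\cite{Kiwi06,BenBook}). Choose coordinates in which the direction at $\varphi(\xi)$ containing $D_0$ is $0$. The directions at $\xi$ that meet the filled Julia set are the roots of the polynomial $\varphi_\xi$, and there are at least two. Hence $\varphi_\xi$ has a finite critical point that is not a root. The corresponding direction contains an escaping critical point of $\varphi$, necessarily $c$. Thus $\val{c-a}=R$ and $\val{v-a}=R^d$ for every finite $a\in A$.

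Consequently each $c-a$ has degree $\Delta$ on $\cS'$, and each $v-a$ has degree $d\Delta$. Theorem~\ref{A} gives $\chi(\cS^\circ)=-(n-1)d\Delta$. The $nd\Delta$ zeros of the functions $v-a$ occupy $nd\Delta-n\Delta-(d-2)\Delta$ distinct points. Adding these points yields $\chi(\cS')=(2-n)\Delta$.

Finally, give weight $1$ to the critical points and weight $d$ to the constant term. The $p_i$-th dynatomic polynomial evaluated at $c_i$ has weighted degree $\sum_{k|p_i}\mu(p_i/k)d^k$, and its leading form is a power of $f(c_i)$. These leading forms and $c-c_1$ vanish together only at $z^d$. When the $p_i$ are distinct the cycles are automatically disjoint, and the weighted B\'ezout theorem gives $\Delta$.
\end{proof}

\begin{remark}
Consider the curve $\cS_p$, $p\ge3$, of quadratic rational maps, in the notation of~\cite{Kiwi25}. Let $A$ be the critical cycle and $v=1-b^2/4a$. Each of the $\eta'_{II}(p)$ bitransitive centers contributes $2$ to the sum in Theorem~\ref{A}. A puncture of $\cS_p$ of multiplicity $\mu_x$ contributes $-\mu_x$, because there $\ord_xv=-\mu_x$ and the cycle avoids the open disk of radius $\val v$ about $v$~\cite[\S5]{Kiwi25}. The multiplicities add up to $2\eta'(p)/3$. Restoring the centers gives Kiwi's formula $\chi(\cS_p)=2\eta'(p)/3-\eta'_{II}(p)$.

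For $z^2+c$ with a marked cycle of period $p\ge2$, let $\nu=\sum_{k|p}\mu(p/k)2^k$. The $\nu/2$ punctures over $c=\infty$ contribute $-2$ each, the $p\nu/2$ superattracting parameters contribute $2$ each, and the parabolic punctures contribute $0$. So $\chi(X)=(1-p)\nu$, which gives the genus formula of~\cite{Bousch} once the punctures are filled.
\end{remark}

\section{Almost Invariant Differentials}\label{s:almost}

In this section $\varphi\in\K(z)$ is any map of degree $d\ge2$, and $q$ is a differential over $\K$ with simple poles such that
$$\nor{\nabla q}\le\varepsilon=e^{-\delta}<\nor q .$$
We study the set $S:=\{\xi\in\H:\nor q_\xi>\varepsilon\}$.

\begin{lemma}\label{l:align}
Let $\xi\in S$ be of type II and $\eta=\varphi(\xi)$. Then $\nor q_\eta\ge\nor q_\xi$, and
$$\varphi_\xi^*q_\eta=\lambda_\xi\,q_\xi\qquad\text{for some real }\lambda_\xi>0 .$$
If $\nor q_\eta=\nor q_\xi$, then $\lambda_\xi\ge\deg\varphi_\xi$.
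\end{lemma}

\begin{proof}
We use the notation of \eqref{eq:branches}. The density
$$\ell_t:=\sum_j|g_{j,t}^*q_t|-\Bigl|\sum_jg_{j,t}^*q_t\Bigr|$$
is defined and nonnegative on the whole sphere. By Lemma~\ref{l:ball}\,(3),
$$\int\ell_t=\int|q_t|-\int|(\varphi_t)_*q_t|\le\int|(\nabla q)_t|=O\bigl(t^\delta\log(1/t)\bigr).$$
For nonzero complex numbers $w_1,\dots,w_d$ and any $j,k$,
$$\sum_i|w_i|-\Bigl|\sum_iw_i\Bigr|\ \ge\ \frac14\min(|w_j|,|w_k|)\,\Bigl|\frac{w_j}{|w_j|}-\frac{w_k}{|w_k|}\Bigr|^2 .$$
Suppose $\alpha_k\le\alpha_j<\delta$. Since $t^{-\alpha_j}\int_U\ell_t\to0$, Fatou's lemma shows that $g_j^*q_{\xi_j}$ and $g_k^*q_{\xi_k}$ have the same argument on $U$. Their ratio is meromorphic, so it is a positive constant.

Let $\alpha=\min_j\alpha_j$, which is less than $\delta$ because $\xi\in S$. The branches with $\alpha_j=\alpha$ do not cancel, so $\nor{\varphi_*q}_\eta=e^{-\alpha}>\varepsilon$. Hence $\nor q_\eta=e^{-\alpha}$ and
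$$q_\eta=\sum_{\alpha_j=\alpha}g_j^*q_{\xi_j}.$$
Every branch with $\xi_j=\xi$ gives a positive multiple of $q_\eta$, so $\lambda_\xi$ exists. If $\nor q_\xi=e^{-\alpha}$, then $\deg\varphi_\xi$ terms of this sum equal $q_\eta/\lambda_\xi$, and the others are positive multiples of $q_\eta$. Thus $\lambda_\xi\ge\deg\varphi_\xi$.
\end{proof}

Comparing orders, we obtain for every direction $D$ at a type II point $\xi\in S$:
\begin{equation}\label{eq:orders}
n(D)+2=\deg_D\varphi_\xi\cdot\bigl(n(\varphi_\xi(D))+2\bigr).
\end{equation}

\begin{lemma}\label{l:structure}
The set $S$ has finitely many components, $\varphi$ permutes them, and $\nor q_{\varphi(\xi)}=\nor q_\xi$ on $S$. Each component $W$ is a component of $\varphi^{-1}(\varphi(W))$, so $\varphi:W\to\varphi(W)$ has a well defined degree. Moreover:
\begin{enumerate}
\item If this degree is $1$, then $\nor{\varphi^*q-q}_\xi\le\varepsilon$ at every type II point $\xi\in W$.
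\item If the first return map to $W$ has degree at least $2$, then $n(D)\le0$ for every direction $D$ based in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm of $q$ increases towards the core of its poles, and its logarithm is piecewise affine on that core. So $S$ has finitely many components. By Lemma~\ref{l:align} and continuity, $\varphi(S)\subset S$. By \eqref{eq:slope} and \eqref{eq:orders}, the ratio $\nor q_{\varphi(\xi)}/\nor q_\xi$ is constant on each component.

If $\eta\in S$ has type II, then $\nor{\varphi_*q}_\eta=\nor q_\eta$. So some preimage of $\eta$ has norm at least $\nor q_\eta$, and by Lemma~\ref{l:align} it has the same norm. Thus $\varphi$ acts surjectively, hence bijectively, on the set of components, and the ratio is $1$ on each. Boundary points of $W$ in $\H$ have norm $\varepsilon$, and so do their images. Therefore $W$ is a component of the preimage of a component of $S$, and it maps onto that component with constant degree.

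In case (1), the preimages of $\varphi(\xi)$ other than $\xi$ lie outside $S$. Let $g_{1,t}$ be the branch belonging to $\xi$. Then \eqref{eq:branches} gives $q_t-g_{1,t}^*q_t=O(t^\delta)$ on $U$, which proves (1).

For (2), let $F$ be the first return map. Fix $h>\varepsilon$, and let $Z$ be the set of directions with $n(D)>0$ based at points of $W$ of norm $h$. These directions lie along the finite tree spanned by the zeros and poles of $q$, and the norm is strictly monotone along them. So $Z$ is finite. Every direction based in $W$ has preimages based in $W$. By \eqref{eq:orders}, those of an element of $Z$ belong to $Z$. Hence $F$ permutes $Z$, and each element has a single preimage, of local degree $\deg(F|_W)\ge2$. Following a cycle in $Z$ contradicts \eqref{eq:orders}. So $Z$ is empty.
\end{proof}

\section{Proof of the Main Lemma}\label{s:main}

Suppose that $\nabla:Q(A)\to Q(B)$ is not an isometry. Let $\cC$ be the core of $B$. It has at least one edge, because $B$ degenerates. Write $l_E$ for the length of an edge $E$, and
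$$M:=2\pi\log(1/|t|).$$

\subsection{Mass along the edges}
Let $q\in Q(B)$ with $\nor q\le1$. Each edge $E$ corresponds to an annulus on which $q$ has no poles. In a coordinate $z$ centered in the inner disk, only the constant Laurent coefficient of $q/(dz/z)^2$ can contribute a term of norm $1$ at interior points of $E$. Let $r_E\in\C$ be the value of this coefficient at $t=0$. For a closed segment of length $l$ inside $E$, consider the corresponding complex annulus. On it, $q_t=(r_E+o(1))(dz/z)^2$ uniformly, and $|dz/z|^2$ has mass $lM$.

The value of $\langle q,\tau\rangle$ at $t=0$ is $\sum_Er_El_E$. Indeed, by Lemma~\ref{l:ball} it suffices to check this for elementary differentials. For these it follows from \eqref{eq:tau}, as $\ord_0\kappa$ is the signed length of $[a,b]\cap[a',b']$. We conclude that
\begin{equation}\label{eq:lower}
\int|q_t|\ \ge\ \bigl(|\langle q,\tau\rangle_t|-o(1)\bigr)M .
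\end{equation}

For each edge $E$ choose an elementary differential with $[a,b]\cap[a',b']=E$, the two segments being equally oriented. Let $p\in Q(B)$ be their sum, normalized so that $\langle p,\tau\rangle=1$. Then $\nor p=1$, and the coefficient $r_E$ of $p$ is $1/\sum l_{E'}$ on every edge. By \eqref{eq:elementary},
\begin{equation}\label{eq:upper}
\int|p_t|\le M+O(1).
\end{equation}

\subsection{An approximate eigenvector}
Define $\Pi q:=q-\langle q,\tau\rangle p$. Both $\nabla$ and $\Pi$ map $Q(A)$ to the kernel of $\langle\cdot,\tau\rangle$ in $Q(B)$, and neither increases norms. The two spaces have the same dimension $k$. In orthonormal bases,
$$\Phi(s):=\det(\nabla-s\Pi)\in\mathfrak O[s],\qquad 0<\val{\Phi(0)}<1 .$$
We claim that there are $s\in\K$ and $q\in Q(A)$ with
\begin{equation}\label{eq:eigen}
0<\val s<1,\qquad\nor q=1,\qquad\nor{\nabla q-s\Pi q}<\val s .
\end{equation}
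If some coefficient of $\Phi$ is a unit, its Newton polygon gives a root with $0<\val s<1$, and we take $q$ in the kernel of $\nabla-s\Pi$. Otherwise all coefficients have absolute value at most some $\gamma<1$. Choose $s$ with $\gamma^{1/k}<\val s<1$. The smallest singular value of $\nabla-s\Pi$ is at most $\gamma^{1/k}$, and the claim follows.

\subsection{The norm of $q$ is constant on $\cC$}
Push-forward does not increase mass, so for every small complex $t$,
$$\operatorname{Re}\int(\nabla q)_t\,\frac{\overline{q_t}}{|q_t|}\ \ge\ \int|q_t|-\int|(\varphi_t)_*q_t|\ \ge\ 0 .$$
Since $s$ has positive order, there is a ray along which $s_t/|s_t|=-1+O(|t|^\beta)$ with $\beta>0$. On this ray, divide by $|s_t|$ and substitute \eqref{eq:eigen}. By Lemma~\ref{l:ball}\,(3) the errors tend to zero, and we get
\begin{equation}\label{eq:key}
\int|q_t|\ \le\ |\langle q,\tau\rangle_t|\cdot\Bigl|\int p_t\,\frac{\overline{q_t}}{|q_t|}\Bigr|+o(1).
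\end{equation}
The left side is bounded below, because $\nor q=1$. So $\langle q,\tau\rangle$ does not vanish at $t=0$.

Suppose $\nor q_\xi$ is not constant on $\cC$. Then some edge contains a segment of positive length on whose annulus
$$q_t=\beta_t\,z^j\,(1+o(1))\,(dz/z)^2$$
uniformly, with $j\ne0$ and $\beta_t\in\C^*$. On this annulus $p_t$ is asymptotic to a positive constant times $(dz/z)^2$. It has mass $(\sigma+o(1))M$ there, for some $\sigma>0$. But integration over circles shows that the annulus contributes only $o(M)$ to $\int p_t\overline{q_t}/|q_t|$. By \eqref{eq:upper}, the whole integral has modulus at most $(1-\sigma+o(1))M$. Then \eqref{eq:key} contradicts \eqref{eq:lower}.

The maximum of $\nor q_\xi$ is attained only on the core of $A$, which lies in $\cC$. Hence
$$\cC=\{\xi:\nor q_\xi=1\}.$$

\subsection{Conclusion}
By \eqref{eq:eigen}, $\nor{\nabla q}\le\val s<1$. So \S\ref{s:almost} applies with $\varepsilon=\val s$, and the set $S$ is connected.

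Each component of the complement of $\cC$ is an open disk containing at most one critical value. Thus the complement of $\varphi^{-1}(\cC)$ is a disjoint union of open disks, and $\varphi^{-1}(\cC)$ is connected. This set meets $S$ and lies in $\varphi^{-1}(S)$. By Lemma~\ref{l:structure}, it is contained in $S$. Therefore $\varphi:S\to S$ has degree $d$, and $\varphi^{-1}(\cC)=\cC$. In particular, $\varphi$ maps complementary disks of $\cC$ onto complementary disks.

Write $v=\varphi^{\circ j}(c)$ with $c$ critical and $j\ge1$. Let $D\ni c$ and $D'\ni v$ be complementary disks. Then $\varphi^{\circ j}:D\to D'$ has degree at least $2$. The disk $D'$ contains no point of $A$, so $n(D')\ge0$. By \eqref{eq:orders}, $n(D)\ge2$. This contradicts Lemma~\ref{l:structure}\,(2) and proves the Main Lemma. \qed

\section{Density of Hyperbolicity}\label{s:density}

In \S\S\ref{ss:exceptional}--\ref{ss:defect} we fix $\varphi\in\K(z)$ of degree at least $2$. We let $\cP$ be the union of the forward orbits of its critical points, these points included.

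\subsection{Exceptional vertices}\label{ss:exceptional}
Let $\Lambda$ be the union of those $\omega$-limit sets of critical points, in the Berkovich line, that are periodic cycles. It is a finite set.

\begin{lemma}\label{l:walk}
Let $F$ be an iterate of $\varphi$ that fixes a type II point $\xi$. Suppose $F_\xi$ fixes a direction $D$ with real multiplier $\lambda\ge1$, and that $D$ contains a point $y\in\cP$. Then there is $\zeta\in\Lambda\cap(\xi,y]$ such that $F$ fixes $[\xi,\zeta]$ pointwise, and acts as $z\mapsto\lambda z$ on the directions at each type II point of $(\xi,\zeta)$, the directions of $y$ and $\xi$ being $0$ and $\infty$. If $\zeta\ne y$, then $\zeta$ has type II, and the direction of $\xi$ is fixed by $F_\zeta$ with multiplier $1/\lambda$.
\end{lemma}

\begin{proof}
Choose a coordinate in which $\xi$ is the Gauss point and $y=0$. Put $R(z)=F(z)/z-\lambda$. Then $|R|<1$ at the points of $(\xi,0)$ close to $\xi$. Wherever this inequality holds, the point is fixed and $F$ acts as $z\mapsto\lambda z$. If it holds on all of $(\xi,0)$, then $R$ has no pole at $0$. In that case $y$ is fixed, and we take $\zeta=y$.

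Otherwise let $\zeta$ be the first point where $|R|=1$. It has type II, and the reduction $\tilde R$ of $R$ at $\zeta$ is nonzero and vanishes at $\infty$. So $\zeta$ is fixed, and $F_\zeta(z)=z(\lambda+\tilde R(z))$ fixes $\infty$ with multiplier $1/\lambda$.

Some direction at $\zeta$ that meets $\cP$ has an infinite orbit. Indeed, if $\deg F_\zeta=1$, then $F_\zeta(z)=\lambda z+b$ with $b\ne0$, and the direction $0$ of $y$ will do. If $\deg F_\zeta\ge2$, then $\infty$ is parabolic, or attracting but not superattracting. It attracts a critical value of $F_\zeta$ with infinite orbit~\cite{Milnor}, and this direction meets $\cP$ by \eqref{eq:good}.

By \eqref{eq:good}, the directions that meet $\cP$ form a forward invariant set. From some time on, our infinite orbit consists of good directions. So the $F$-orbit of some point of $\cP$ runs through pairwise distinct directions at $\zeta$. It therefore converges to $\zeta$, and $\zeta\in\Lambda$.
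\end{proof}

Call a type II point $\xi$ \emph{exceptional} if it is fixed by an iterate $F$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $F_\xi$ is the identity, and at least three directions at $\xi$ meet $\cP$.
\item[(ii)] $\deg F_\xi\ge2$, and $F_\xi$ fixes, with real multiplier $\lambda>1$, a direction that meets $\cP$.
\end{enumerate}

\begin{lemma}\label{l:finite}
The set $\cV$ of exceptional points is finite. At a point of type \textup{(i)}, only finitely many directions meet $\cP$.
\end{lemma}

\begin{proof}
In case (i), Lemma~\ref{l:walk} shows that every direction meeting $\cP$ meets $\Lambda$. So there are finitely many such directions, and $\xi$ is a branch point of the convex hull of $\Lambda$.

In case (ii), Lemma~\ref{l:walk} assigns to $\xi$ a point $\zeta\in\Lambda$ and the direction at $\zeta$ containing $\xi$. There are finitely many possible pairs: either $\zeta$ is classical, or the direction is an attracting periodic point of the first return map of $T_\zeta$. Suppose $\xi\ne\xi'$ give the same pair, and pass to a common iterate. The segments $[\zeta,\xi]$ and $[\zeta,\xi']$ have a common initial part. It cannot end at $\xi$ or $\xi'$, since the degree is at least $2$ at these points and is $1$ inside the segments. It cannot end at an interior point of both, since $z\mapsto\lambda z$ does not fix three directions. So the pair determines $\xi$.
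\end{proof}

\subsection{A uniform bound for the determinant}\label{ss:defect}

\begin{proposition}\label{p:defect}
Suppose that the Julia set of $\varphi$ contains a classical point. Then there is $C>0$ such that $\val{\det(\nabla|_{Q(A)})}\ge C$ for every finite $A\subset\cP$ with $|A|\ge3$.
\end{proposition}

\begin{proof}
Let $q\in Q(A)$ satisfy $\nor{\nabla q}\le\varepsilon<\nor q=1$, and put $T=\{\xi:\nor q_\xi=1\}$. This is a finite union of points and segments, and $\varphi(T)\subset T$ by Lemma~\ref{l:structure}.

\smallskip
\emph{Step 1: for some $\xi\in T\cap\cV$, the differential $q_\xi$ has a simple pole.}
By \eqref{eq:slope}, a direction based in $T$ has $n(D)\ge-2$, with equality exactly when it runs along $T$. Since the orders add up to $-4$, there are directions with $n(D)=-1$ at each endpoint or isolated point of $T$. The directions based in $T$ with $n(D)=-1$ form a finite set, which is forward invariant by \eqref{eq:orders}. So one of them, based at $\xi$, is fixed by an iterate $F$.

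By Lemma~\ref{l:align}, $F_\xi^*q_\xi=\lambda q_\xi$ with $\lambda\ge\deg F_\xi$. Comparing residues shows that $\lambda$ is the multiplier of $D$. Every pole of $q_\xi$ is a direction that meets $\cP$. If $\deg F_\xi\ge2$, then $\xi$ is of type (ii). Otherwise $F_\xi$ permutes the poles of $q_\xi$, of which there are at least three. So it has finite order, $\lambda=1$, and $F_\xi$ is the identity. Then $\xi$ is of type (i).

\smallskip
\emph{Step 2: the number of singular values less than $1$ is bounded.}
This number is the dimension of the complex vector space
$$K_A:=\{q\in Q(A):\nor q\le1,\ \nor{\nabla q}<1\}\,/\,\{q:\nor q<1\}.$$
For $\xi\in\cV$, map $q$ to $q_\xi$ if $\nor q_\xi=1$, and to $0$ otherwise. These maps are linear on $K_A$, and by Step 1 they are jointly injective. At a point of type (i), the image consists of differentials with at most double poles in a finite set independent of $A$. At a point of type (ii), the image consists of eigenvectors of $F_\xi^*$, so they share one eigenvalue. The ratio of two of them is an $F_\xi$-invariant rational function, hence constant. Thus $\dim K_A$ is bounded independently of $A$.

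\smallskip
\emph{Step 3: $\varepsilon$ is bounded below.}
Take $\xi$ from Step 1, and let $W$ be the component of $S$ containing it. Since $\cV$ is finite, it suffices to bound $\varepsilon$ in terms of $\xi$.

Suppose the first return map to $W$ has degree $1$. Then $\xi$ is of type (i). Let $F$ be the first iterate that fixes $\xi$ with $F_\xi$ the identity. Applying Lemma~\ref{l:structure}\,(1) along the orbit of $\xi$ gives $\nor{F^*q-q}_\xi\le\varepsilon$. In a coordinate at $\xi$, write $q=h\,dz^2$ and $F(z)=z+bY(z)$, with $|Y|_\xi=1$ and $0<\val b<1$. Then
$$F^*q-q=b\,(Yh'+2Y'h)\,dz^2+\text{terms of norm at most }\val b^2 .$$
If $\varepsilon<\val b$, the reductions satisfy $(\tilde Y^2\tilde h)'=0$. All zeros and poles of $q_\xi$ then have even order, contrary to Step 1. Hence $\varepsilon\ge\val b$.

Suppose the first return map has degree at least $2$. By Lemma~\ref{l:structure}\,(2) and \eqref{eq:slope}, all slopes of $\log\nor q$ in $W$ are at least $-2$. So $W$ contains the open ball of radius $\frac12\log(1/\varepsilon)$ about $\xi$. If $\varepsilon$ is small enough, this ball contains $\varphi^{-1}(\xi)$. Then $\varphi:W\to W$ has degree $d$, and $T\cap W$ is a compact, completely invariant subset of $\H$. The backward orbit of $\xi$ accumulates on the whole Julia set, so the Julia set lies in $\H$. This contradicts the hypothesis.

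\smallskip
By Step 3 the singular values are bounded below, and by Step 2 boundedly many of them differ from $1$.
\end{proof}

\subsection{Persistent infinite critical orbits}
Let $\cF$ be $\Rat_d(\L)$ or $\Poly_d(\L)$. Let $\Omega\subset\cF$ be a nonempty open set. After shrinking $\Omega$, we may assume that it contains no flexible Latt\`es map, and that the critical points are simple and depend analytically on the map. For polynomials the last condition refers to the finite critical points.

\begin{proposition}\label{p:tails}
The set $\Omega$ contains a map over $\K$ all of whose critical points in the Julia set are preperiodic.
\end{proposition}

\begin{proof}
Choose a map in $\Omega$ minimizing the number $m$ of grand orbits of non-preperiodic critical points. Let $Z$ be the variety of critically marked maps in $\cF$ that satisfy all its critical orbit relations. It is defined over $\Q$, so its $\K$-points are dense in its $\L$-points. If $m=0$, any nearby $\K$-point will do. Assume $m\ge1$.

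Let $A_0$ consist of the finite critical orbits and long initial segments of the infinite ones. We may arrange that $|A_0|\ge3$ and that $\cP$ is the disjoint union of $A_0$ and the forward orbits of $m$ points $y_1,\dots,y_m$, where the image of $A_0$ lies in $A_0\cup\{y_1,\dots,y_m\}$. Write $y_{j,N}$ for the $N$-th iterate of $y_j$, and $A_{N+1}:=A_N\cup\{y_{1,N},\dots,y_{m,N}\}$.

By Theorem~\ref{t:epstein}, a neighborhood of our map in $Z$ is parametrized by a closed unit polydisk. Choose it inside $\Omega$, and so small that the points of $A_1$ stay distinct. Any other coincidence between two points of $\cP$ would lower $m$. So all the points of $\cP$ stay distinct on the polydisk. Let $\varphi$ be a $\K$-point of the polydisk. We show that every $y_j$ is in the Fatou set of $\varphi$. Suppose not, so that Proposition~\ref{p:defect} applies.

\smallskip
\emph{A lower bound for the quotient norms.}
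Each cross-ratio $\kappa$ of four points of $\cP$ is an analytic function without zeros on the polydisk. Hence $\val{\partial_i\kappa/\kappa}\le1$ for every coordinate vector $\partial_i$. By Lemma~\ref{l:ball}\,(1),
$$\val{\langle q,\partial_i\rangle}\le\nor q\qquad\text{for all }q\in Q(A_N)\text{ and all }N .$$
By Theorem~\ref{t:epstein}, the cokernels $Q(A_{N+1})/\nabla Q(A_N)$ are all identified, compatibly with inclusions, with the $m$-dimensional cotangent space $V$ to $Z$ modulo conjugacy. Their quotient norms $\nor\cdot_N$ all dominate the fixed norm $\max_i\val{\langle\cdot,\partial_i\rangle}$. Consequently,
\begin{equation}\label{eq:volume}
\inf_N\nor\theta_N>0\qquad\text{for every nonzero }\theta\in\textstyle\bigwedge^mV .
\end{equation}

\emph{Comparison with dynamical derivatives.}
Choose a coordinate with $\infty\in A_0$. Pick $p_{j,N}\in Q(A_N\cup\{y_{j,N}\})$ with residue $1$ at $y_{j,N}$. Given a basis $q_1,\dots,q_k$ of $Q(A_N)$, define $\theta_N\in\bigwedge^mV$ by
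$$\nabla q_1\wedge\dots\wedge\nabla q_k\wedge\theta_N=q_1\wedge\dots\wedge q_k\wedge p_{1,N}\wedge\dots\wedge p_{m,N}.$$
Modulo $Q(A_{N+1})$ we have $\nabla p_{j,N}\equiv-p_{j,N+1}/\varphi'(y_{j,N})$. Therefore
$$\theta_{N+1}=\pm\prod_j\varphi'(y_{j,N})\cdot\theta_N .$$
Let $\rho_{j,N}$ be the distance from $y_{j,N}$ to the finite points of $A_N\cup\{y_{i,N}:i<j\}$, and put
$$r_{j,N}:=\rho_{j,N}\big/\val{(\varphi^{\circ N})'(y_j)}.$$
By \eqref{eq:det} and Lemma~\ref{l:ball}\,(2),
$$\prod_jr_{j,N}=\val{\det(\nabla|_{Q(A_N)})}\cdot\nor{\theta_0}_N .$$
By Proposition~\ref{p:defect} and \eqref{eq:volume}, this product is bounded below.

The open disk of radius $\rho_{j,N}$ about $y_{j,N}$ avoids $A_N$, which contains $\varphi^{\circ N}(A_0)$ and the critical values of $\varphi^{\circ N}$. So it pulls back bijectively to a disk about $y_j$ that avoids $A_0$. This disk has radius $r_{j,N}$. Hence the $r_{j,N}$ are bounded above, and then each of them is bounded below by some $r>0$. On the open disk of radius $r$ about $y_j$, all iterates of $\varphi$ omit $A_0$. By Hsia's form of Montel's theorem~\cite{Hsia}, every $y_j$ is in the Fatou set, a contradiction.
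\end{proof}

\subsection{Proof of Theorem~\ref{C}}

\begin{lemma}\label{l:stable}
Let $\varphi\in\K(z)$, and let $z_0\in\pone_\L$ be in its Fatou set. Then some disk about $z_0$ lies in the Fatou set of every map close to $\varphi$.
\end{lemma}

\begin{proof}
The coefficients of $\varphi$ lie in a discretely valued field of residue characteristic zero. We use Rivera-Letelier's classification of periodic Fatou components~\cite{RL} and Benedetto's theorem on wandering domains over such fields~\cite{BenWander}; see also~\cite[Chapters 9 and 11]{BenBook}. They show that one of the following holds:
\begin{itemize}
\item The orbit of $z_0$ converges to an attracting cycle.
\item It enters a periodic component with finite boundary, on which the return map is bijective, and hence an isometry for the metric of $\H$.
\item It eventually follows an infinite orbit of good directions at the points of a cycle of type II points.
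\end{itemize}
In each case there are open spherical disks $D_n\ni\varphi^{\circ n}(z_0)$ with $\varphi(D_n)\subset D_{n+1}$, whose radii are at most $1$ and are bounded below. A map $\psi$ close to $\varphi$ is uniformly close to it in the spherical metric. So $\psi(D_n)\subset D_{n+1}$ for all $n$, and the iterates of $\psi$ are equicontinuous on $D_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Among the maps of $\Omega$ defined over $\K$, choose one with the largest number of critical points in the Fatou set. By Lemma~\ref{l:stable}, we may shrink $\Omega$ so that these critical points are in the Fatou set throughout $\Omega$. We claim that there are no other critical points. The theorem then follows, since $\Omega$ was arbitrary.

Suppose $c$ is another critical point. By maximality, it is in the Julia set at every $\K$-point of $\Omega$. By Proposition~\ref{p:tails}, there is a $\K$-point $\varphi\in\Omega$ for which some iterate $\varphi^{\circ j}(c)$ is a periodic point $x$. Let $p$ be its period and $\lambda$ its multiplier. As $x$ is in the Julia set, $\val\lambda>1$.

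Every rational map over $\L$ has a non-repelling fixed point~\cite{BenBook}. By Lemma~\ref{l:stable}, some open disk $D$ lies in the Fatou set of all maps in a small polydisk about $\varphi$. The orbit of $c$ avoids $D$ at the $\K$-points of this polydisk, and by continuity at all its points. Take a coordinate with $\infty\in D$, and let $x(\psi)$ be the analytic continuation of $x$. The analytic functions
$$h_n(\psi):=\psi^{\circ(j+np)}(c(\psi))-x(\psi)$$
are uniformly bounded on the polydisk, and they vanish at $\varphi$. If $h_0\not\equiv0$, the lowest order Taylor term of $h_n$ at $\varphi$ is $\lambda^n$ times that of $h_0$. This contradicts the Cauchy estimates. So $h_0\equiv0$.

The existence of a critical point satisfying $\psi^{\circ(j+p)}(c)=\psi^{\circ j}(c)$ is a Zariski closed condition; for polynomials we consider only finite critical points. It holds on an open set, hence on all of $\cF$. But it fails for the polynomial $z^d+1$. In $\Rat_d$ it fails for $\gamma(z^d)$ with $\gamma$ a generic M\"obius transformation, by the same example applied to each of the two critical points. This contradiction proves the claim.
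\end{proof}

\end{document}
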